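# Kudla's arithmetic Siegel–Weil formula at arbitrary level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kudla's arithmetic Siegel–Weil formula for the nonsingular Fourier coefficients supported at an odd prime. The result holds for GSpin Shimura varieties over $\mathbb Q$ of every positive dimension, for every Schwartz function, and at arbitrarily deep level. The proof identifies a special difference cycle, in the sense of He–Shi–Yang, with the fundamental cycle of a flat integral model.

## 1. Introduction

Let $(V,Q)$ be a rational quadratic space of signature $(m-2,2)$, with $m\ge3$. Put $n=m-1$ and $G=\mathrm{GSpin}(V)$. Kudla [Ku] conjectured that the intersection numbers of $n$ special divisors on an integral model of the Shimura variety of $G$ are Fourier coefficients of $E'(\tau,0,\varphi)$. Here $E(\tau,s,\varphi)$ is the incoherent Siegel Eisenstein series of genus $n$ and weight $m/2$ attached to a Schwartz function $\varphi\in\mathscr S(V(\mathbb A_f)^n)$.

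For positive definite $T\in\mathrm{Sym}_n(\mathbb Q)$, let $\mathrm{Diff}(T)$ be the set of primes $\ell$ such that $V_\ell$ does not represent $T$. This set has odd cardinality, and $E'_T(\tau,0,\varphi)$ vanishes unless it consists of a single prime $p$.

### Previous results

For nonsingular $T$ that is not positive definite, the conjecture is known at every level, by Garcia–Sankaran [GS] and Bruinier–Yang [BY]. For positive definite $T$ and odd $p$, the best results known to me are the following.

* Li–Zhang [LZ] prove it in all dimensions when $\varphi_p$ is the characteristic function of $L_p^n$ for a self-dual lattice $L_p$. X. Li [Li] extends this to totally real fields.
* He–Zhang–Zhu [HZZ] prove the local formula in all dimensions for almost self-dual lattices, that is, when $[L_p^\vee:L_p]=p$.
* Other levels have been treated for $m\le4$. Examples are Shimura curves [KR], the curves $X_0(N)$ [Zh], and products of Shimura curves [HZ].

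The unitary analogue is known at several maximal parahoric levels [HLSY, Luo]. At Iwahori level it is a conjecture, proved in rank two [CHLZ].

### New results

Fix an odd prime $p$. Let $L\subset V$ be **any** $\mathbb Z_{(p)}$-lattice on which $Q$ is integral. Put $K_L=G(\mathbb Q_p)\cap C(L_p)^\times$, where $C$ denotes the Clifford algebra. This group stabilizes $L_p$ and acts trivially on $L^\vee/L$.

Let $\mathscr S_L$ be the space of Schwartz functions that, in the $p$-adic variable, are supported on $(L_p^\vee)^n$ and invariant under $L_p^n$. Every Schwartz function lies in $\mathscr S_L$ for some $L$.

Let $K=K_pK^p$ be a compact open subgroup with $K_p\subset K_L$. Embed $L$ primitively in a self-dual lattice $L^\diamond$, and let $\mathcal M_K$ be the normalization in $\mathrm{Sh}_K$ of the smooth model attached to $L^\diamond$. It carries special divisors, with intersection numbers $\mathrm{Int}_K(T,\varphi)$ defined in §2.3. For maximal $L$ and $K_p=K_L$, these are the standard model and divisors of Andreatta–Goren–Howard–Madapusi Pera [AGHM].

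**Theorem A.** *For all $L$, $L^\diamond$ and $K$ as above, all $K$-invariant $\varphi\in\mathscr S_L$, and all positive definite $T$ with $p\in\mathrm{Diff}(T)$,*
$$\mathrm{Int}_K(T,\varphi)\,q^T=\frac{(-1)^n}{\mathrm{vol}(K)}\,E'_T(\tau,0,\varphi),\qquad q^T=e^{2\pi i\,\mathrm{tr}(T\tau)}.$$
*The Haar measure, defined in §2.4, depends only on $V$.*

If $p\notin\mathrm{Diff}(T)$, the corresponding cycle on $\mathcal M_K$ is empty.

The Eisenstein series in Theorem A is formed with the standard section, so there are no correction terms. The formulas of [KR, HZ] do have correction terms, but they concern different integral models and divisors.

The main geometric input is the following theorem.

**Theorem B.** *Let $L^\diamond$ be a self-dual $\mathbb Z_{(p)}$-lattice of signature $(N-2,2)$, and let $\Lambda$ be a positive definite $\mathbb Z_{(p)}$-lattice of rank $r\le N-2$. Suppose that $2r<N$, or that a finite-index sublattice of $\Lambda_p$ embeds primitively in $L_p^\diamond$. Then the special cycles attached to $\Lambda$ on the smooth model are flat local complete intersections over $\mathbb Z_{(p)}$, of relative dimension $N-2-r$.*

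Howard–Madapusi [HM] proved this, together with reducedness, for $r\le(N-6)/3$.

The prime $2$ and singular $T$ are not treated in this paper.

### Method

He–Shi–Yang [HSY] introduced the difference cycle of a lattice $\Lambda$. It is an alternating sum of the derived special cycles of overlattices of $\Lambda$, and it matches a primitive local density. They used it to compute on a fixed Rapoport–Zink space.

We use it to change the level, by taking $\Lambda=L^\perp\subset L^\diamond$. Theorem B shows that this difference cycle has no vertical part, however degenerate $L$ is modulo $p$. It therefore computes intersection numbers on $\mathcal M_K$, and nothing needs to be known about the singularities of $\mathcal M_K$.

In rank one, difference cycles are the difference divisors of Terstiege [Te], and Zhu [Zh] used them to change the level for $X_0(N)$. The tangent space argument in §3 is adapted from Ogus [Og]. Factorizations of primitive densities, as in §6, go back to Kitaoka [Kit].

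## 2. Definitions and standard facts

Write $[x,y]=Q(x+y)-Q(x)-Q(y)$. For a tuple $x$, write $Q(x)=\frac12([x_i,x_j])$. A tuple in a lattice is *primitive* if it is linearly independent modulo $p$. Put $\mathbb F=\overline{\mathbb F}_p$ and $\breve{\mathbb Z}_p=W(\mathbb F)$.

A *generalized Cartier divisor* is a finite unramified morphism that, étale locally on source and target, is an effective Cartier divisor.

### 2.1. The self-dual model

Let $L^\diamond\subset V^\diamond$ be a self-dual $\mathbb Z_{(p)}$-lattice of signature $(N-2,2)$, with $N\geq 3$. Put $G^\diamond=\mathrm{GSpin}(V^\diamond)$ and $K_p^\diamond=\mathrm{GSpin}(L_p^\diamond)$. For neat $K^\diamond=K_p^\diamond K^{\diamond p}$, let $X$ be the integral canonical model [Ki, MP]. It is smooth of relative dimension $N-2$ over $\mathbb Z_{(p)}$.

For a connected $X$-scheme $B$, let $L^\diamond(B)$ be the positive definite $\mathbb Z_{(p)}$-lattice of special endomorphisms of the Kuga–Satake abelian scheme. The prime-to-$p$ realization of a $d$-tuple of special endomorphisms is a $K^{\diamond p}$-orbit in $V^\diamond(\mathbb A_f^p)^d$.

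Call $u\in V^\diamond(\mathbb A_f^p)^d$ *admissible* if $Q(u)$ is rational and positive definite. Let $Z(u)\to X$ classify the tuples in $L^\diamond(B)^d$ with realization $K^{\diamond p}u$. The usual special cycles are finite disjoint unions of these. The scheme $Z(u)$ is open and closed in $Z(u_1)\times_X\cdots\times_XZ(u_d)$.

We use the following facts.

**(F1)** ([MP, §§5–6], [AGHM, §4], [HM, §2].) The map $Z(u)\to X$ is finite and unramified. For $d=1$ it is a generalized Cartier divisor. The generic fibre of $Z(u)$ is empty or smooth of codimension $d$, and
$$Z(u)(\mathbb C)=G^\diamond(\mathbb Q)\backslash\{(z,x,g)\}/K^\diamond .$$
Here $z$ lies in the symmetric domain, $x\in(V^\diamond)^d$ is orthogonal to $z$, and $g\in G^\diamond(\mathbb A_f)$ satisfies $g^{-1}x\in(L_p^\diamond)^d\times K^{\diamond p}u$.

**(F2)** ([MP, §§4–5], [AGHM, §4.3].) On $X_{\mathbb F}$ there is a crystal $\mathbf V$ of self-dual quadratic modules of rank $N$. Its de Rham bundle contains an isotropic line bundle $\mathrm{Fil}^1$, with orthogonal complement $\mathrm{Fil}^0$. The connection induces an isomorphism
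$$T_{X_{\mathbb F}}\cong\mathrm{Hom}(\mathrm{Fil}^1,\mathrm{Fil}^0/\mathrm{Fil}^1).$$
For $z\in X(\mathbb F)$, Frobenius is a semilinear isometry $\Phi$ of $\mathbf V_z[1/p]$ with Hodge slopes $(-1,0,\dots,0,1)$. The space $\mathrm{Fil}^i_z$ is the image modulo $p$ of $\{a\in\mathbf V_z:\Phi a\in p^i\mathbf V_z\}$.

Special endomorphisms define sections of $\mathbf V$, compatibly with the quadratic forms. Their values at $z$ lie in
$$\Pi_z:=\mathbf V_z^{\Phi=1}.$$

**(F3)** ([HP, §§4–7].) The supersingular locus, where all Newton slopes of $\Phi$ vanish, is projective. For supersingular $z$, the space $\Pi_z[1/p]$ has the same dimension and determinant as $V_p^\diamond$, but is not isometric to it. One has $p\Pi_z^\vee\subset\Pi_z\subset\Pi_z^\vee$, and $t(z)=\dim_{\mathbb F_p}\Pi_z^\vee/\Pi_z$ is even. The locus of supersingular points with $t(z)\le2j$ has dimension at most $j-1$.

### 2.2. Intersection numbers

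Let $Y\to X$ be finite, let $\mathcal F$ be a coherent sheaf on $Y$, and let $D_1,\dots,D_d$ be generalized Cartier divisors on $X$. Let $\mathcal T_j$ be the homology sheaves of
$$\mathcal F\otimes^{\mathbf L}_{\mathcal O_X}\mathcal O_{D_1}\otimes^{\mathbf L}_{\mathcal O_X}\cdots\otimes^{\mathbf L}_{\mathcal O_X}\mathcal O_{D_d}.$$
They are coherent sheaves on $Y\times_XD_1\times_X\cdots\times_XD_d$. Étale locally, they are the Koszul homology of $\mathcal F$ with respect to equations of the $D_i$.

Let $Z$ be an open and closed subscheme of this fibre product that is proper with empty generic fibre. Put
$$\chi(Z;\mathcal F\cdot D_1\cdots D_d)=\sum_{i,j}(-1)^{i+j}\,\mathrm{length}_{\mathbb Z_{(p)}}H^i(Z,\mathcal T_j).$$

For a point $y$, let $\delta(y)$ be the transcendence degree of its residue field over the prime field, plus $1$ in characteristic zero. This dimension function is preserved by finite morphisms.

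**Lemma 1.** *Suppose $\delta\le d$ on $Y$. Then $\chi(Z;\mathcal F\cdot D_1\cdots D_d)$ is a linear function of the lengths of $\mathcal F$ at the points with $\delta=d$.*

*Proof.* Let $G_0(Y)$ be the Grothendieck group of coherent sheaves. Let $F_a$ be the subgroup generated by sheaves supported where $\delta\le a$. By dévissage, an integral combination of such sheaves lies in $F_{a-1}$ if its total length vanishes at each point with $\delta=a$.

A single divisor $D$ defines a homomorphism
$$D^!:G_0(Y)\to G_0(Y\times_XD),\qquad[\mathcal F]\mapsto[\mathcal T_0]-[\mathcal T_1].$$
Suppose $\mathcal F$ is supported where $\delta\le a$. Then so are $\mathcal T_0$ and $\mathcal T_1$. At a point with $\delta=a$, after strict henselization, they are the cokernel and kernel of an endomorphism of a module of finite length. Their lengths therefore agree. Hence $D^!F_a\subset F_{a-1}$, for every finite $X$-scheme $Y$.

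The long exact sequences for Tor give $\sum_j(-1)^j[\mathcal T_j]=D_d^!\cdots D_1^![\mathcal F]$. This operator maps $F_{d-1}$ to $F_{-1}=0$, which proves the lemma. ∎

### 2.3. The model attached to an arbitrary lattice

Choose a primitive isometric embedding $L\subset L^\diamond$, with $L^\diamond$ as in §2.1. Put $\Lambda=L^\perp$. This is a positive definite lattice of rank $r=N-m$. Fix a basis $e=(e_1,\dots,e_r)$ of it.

Such an embedding exists. Diagonalize $L$ and choose a positive definite $\Lambda$ with $\Lambda_p\cong(L_p,-Q)$. Then take
$$L_p^\diamond=\{(a,b)\in L_p^\vee\oplus L_p^\vee:a\equiv b\bmod L_p\}$$
with the form $Q(a)-Q(b)$. The arguments below apply to every choice of $L^\diamond$.

The group $G$ is the stabilizer of $e$ in $G^\diamond$, and $K_L=G(\mathbb Q_p)\cap K_p^\diamond$. The projections identify $L^\diamond/(L\oplus\Lambda)$ with both $L^\vee/L$ and $\Lambda^\vee/\Lambda$. Thus for each $\mu\in L^\vee$ there is $\nu\in\Lambda^\vee$, unique modulo $\Lambda$, such that $\mu+\nu\in L^\diamond$.

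Call $K$ *small* if it is contained in a neat $K^\diamond$ as in §2.1. For small $K$, let $\mathcal M_K$ be the normalization of $X$ in $\mathrm{Sh}_K$. It is normal, flat over $\mathbb Z_{(p)}$, finite over $X$, and independent of $K^{\diamond p}$.

The tautological embedding $\iota:\Lambda\to L^\diamond(\mathrm{Sh}_K)$ and the $K^p$-level structure extend to $\mathcal M_K$ by normality. As in [AGHM, §4.5], for a connected $\mathcal M_K$-scheme $B$ put
$$V_\mu(B)=\{x\in L^\diamond(B)_{\mathbb Q}:\ x\perp\iota(\Lambda),\ \ x+\iota(\nu)\in L^\diamond(B)\}.$$
For $\mu\in(L^\vee/L)^d$ and admissible $v\in V(\mathbb A_f^p)^d$, let $\mathcal Z_K(\mu,v)$ classify the tuples in $\prod_iV_{\mu_i}(B)$ with realization $K^pv$. Its generic fibre is Kudla's special cycle.

The map $x\mapsto x+\iota(\nu_i)$ identifies $\mathcal Z_K(\mu_i,v_i)$ with an open and closed subscheme of $\mathcal M_K\times_XD_i$, where
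$$D_i=Z(v_i+\nu_i).$$
Its generic fibre is a divisor, and $\mathcal M_K$ is normal and flat. So the local equation of $D_i$ remains a nonzerodivisor along it, and $\mathcal Z_K(\mu_i,v_i)$ is a generalized Cartier divisor on $\mathcal M_K$.

For $d=n$, define
$$\chi_K(\mu,v)=\chi\bigl(\mathcal Z_K(\mu,v),\ \mathcal O_{\mathcal Z_K(\mu_1,v_1)}\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}\mathcal O_{\mathcal Z_K(\mu_n,v_n)}\bigr),$$
with tensor products over $\mathcal M_K$. This is finite, because $\mathcal Z_K(\mu,v)$ is finite over $Z(e,v+\nu)$, which is proper with empty generic fibre by Proposition 4. By the preceding paragraph,
$$\chi_K(\mu,v)=\chi\bigl(\mathcal Z_K(\mu,v);\mathcal O_{\mathcal M_K}\cdot D_1\cdots D_n\bigr).\tag{1}$$

Let $\Omega_T^p=\{v\in V(\mathbb A_f^p)^n:Q(v)=T\}$. The weighted intersection number is the finite sum
$$\mathrm{Int}_K(T,\varphi)=\sum_{\mu\in(L^\vee/L)^n}\ \sum_{v\in K^p\backslash\Omega_T^p}\varphi(\mu,v)\,\chi_K(\mu,v)\log p.$$
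If $p\notin\mathrm{Diff}(T)$, then $\mathrm{Diff}(T)$ contains another prime, so $\Omega_T^p$ is empty.

**Lemma 2.** *For small $K'\subset K$, we have $\mathrm{Int}_{K'}(T,\varphi)=[K:K']\,\mathrm{Int}_K(T,\varphi)$.*

*Proof.* The map $\pi:\mathcal M_{K'}\to\mathcal M_K$ is finite of generic degree $[K:K']$. The preimage of $\mathcal Z_K(\mu,v)$ is the disjoint union of the $\mathcal Z_{K'}(\mu,v')$ for $v'\in K'^p\backslash K^pv$. Apply (1) and Lemma 1 to $\pi_*\mathcal O_{\mathcal M_{K'}}$. ∎

If $K$ is not small, the model is a stack. As usual, $\mathrm{Int}_K$ is then $[K:K']^{-1}\mathrm{Int}_{K'}$ for any small $K'\subset K$.

### 2.4. Measures and Eisenstein series

We use the standard additive character and self-dual measures, as in [BY, §2]. For a quadratic space $U$ over a completion of $\mathbb Q$ and a nonsingular symmetric matrix $S$ of size $d$, put
$$\Omega_S(U)=\{x\in U^d:Q(x)=S\}.$$
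Let $\sigma_S$ be the measure on $\Omega_S(U)$ obtained as the quotient of the measures on $U^d$ and $\mathrm{Sym}_d$. For $A\in\mathrm{GL}_d$ and measurable $C\subset\Omega_S(U)$, a change of variables gives
$$\sigma_S(C)=|\det A|^{\,d+1-\dim U}\,\sigma_{{}^tASA}(CA).\tag{2}$$

If $\dim U=d+1$, then $\Omega_S(U)$ is empty or a torsor under $\mathrm{SO}(U)$. The resulting Haar measure on $\mathrm{SO}(U)$ is independent of $S$ and of the base point [BY, §2.2]. We always use these measures.

Write $\bar K$ for the image of $K$ in $\mathrm{SO}(V)(\mathbb A_f)$, and put
$$i(K)=[\widehat{\mathbb Z}^\times:K\cap\mathbb A_f^\times],\qquad \mathrm{vol}(K)=\frac{\mathrm{vol}(\mathrm{SO}(m,\mathbb R))\,\mathrm{vol}(\bar K)}{i(K)}.$$
This defines a Haar measure on $G(\mathbb A_f)$.

Now let $U$ be a space over $\mathbb Q_p$, let $\phi\in\mathscr S(U^d)$, and let $H$ be the self-dual hyperbolic plane over $\mathbb Z_p$. There is a Laurent polynomial $\alpha(s,S,\phi)$ in $p^{-s}$ such that, for every integer $k\ge0$,
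$$\alpha(k,S,\phi)=\int_{\Omega_S(U\perp H^k[1/p])}\phi\otimes\mathbf 1_{(H^k)^d}\ d\sigma_S .$$
If $\dim U=d+1$, the local Whittaker function of the standard section attached to $\phi$ is a Weil index times $\alpha(s,S,\phi)$. See [Ku, Appendix] for these facts. We abbreviate $\alpha^\diamond(s,S)=\alpha(s,S,\mathbf 1_{(L_p^\diamond)^d})$.

Suppose $T$ is positive definite, $p\in\mathrm{Diff}(T)$, and $\varphi=\varphi_p\otimes\varphi^p$. The factor at $p$ in the Euler product for $E_T$ vanishes at $s=0$. The other factors are given at $s=0$ by the local Siegel–Weil formula [BY, §2.2]. By incoherence, the Weil indices have product $(-1)^n$. Hence
$$E'_T(\tau,0,\varphi)=(-1)^n\,\mathrm{vol}(\mathrm{SO}(m,\mathbb R))\ \alpha'(0,T,\varphi_p)\int_{\Omega_T^p}\varphi^p\,d\sigma_T\cdot q^T.\tag{3}$$

## 3. Proof of Theorem B

**Lemma 3.** *If $z\in X(\mathbb F)$ is not supersingular, then $\Pi_z\otimes_{\mathbb Z_p}\mathbb F\to\mathrm{Fil}_z^0/\mathrm{Fil}_z^1$ is injective.*

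*Proof.* The Newton slopes of $\Phi$ are symmetric about $0$. Let $h\ge1$ be the number of negative slopes. Their sum is a negative integer. It is at least $-1$, because the Newton polygon lies above the Hodge polygon. So $(h,-1)$ and $(N-h,-1)$ are break points of the Newton polygon that lie on the Hodge polygon.

Katz's Newton–Hodge decomposition [Ka, Theorem 1.6.1] splits an $F$-crystal at any such point, compatibly with both polygons. Applied to $p\Phi$, it gives
$$\mathbf V_z=A_-\oplus A_0\oplus A_+,$$
according to the sign of the Newton slopes, and all Hodge slopes of $A_0$ are zero.

Thus $\Phi A_0=A_0$, so $A_0=\Pi_z\otimes\breve{\mathbb Z}_p$. By (F2), the Hodge filtration is compatible with this direct sum. Hence $A_0/p$ lies in $\mathrm{Fil}^0_z$ and meets $\mathrm{Fil}^1_z$ trivially. ∎

Let $\Lambda$ be as in Theorem B. Let $Z=Z(u)$, where $Q(u)$ is the moment matrix of a basis of $\Lambda$. In this section put $m=N-r$. We first show that $\dim Z_{\mathbb F}\le m-2$.

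**Step 1: the supersingular locus.** At a supersingular point $z$ of $Z$, the lattice $\Lambda_p$ embeds in $\Pi_z$. By (F3), it suffices to prove $t(z)<2m$. If $2r<N$, this follows from $t(z)\le N<2m$.

In the other case, replace $\Lambda_p$ by a finite-index sublattice that is primitive in $L_p^\diamond$. Write $\Lambda_p=\Lambda_0\perp\Lambda_1$, with $\Lambda_0$ self-dual and $[\Lambda_1,\Lambda_1]\subset p\mathbb Z_p$. Let $a$ be the rank of $\Lambda_1$. Splitting off $\Lambda_0$ gives
$$L_p^\diamond=\Lambda_0\perp M_1,\qquad\Pi_z=\Lambda_0\perp\Pi_1,$$
where $M_1$ and $\Pi_1$ have rank $m+a$.

The space $\Lambda_1/p$ is a totally isotropic subspace of the nondegenerate space $M_1/p$. Hence $a\le m$, and $t(z)\le m+a\le2m$.

Suppose $t(z)=2m$. Then $a=m$, so $M_1/p$ is hyperbolic and $M_1\cong H^m$. Also $\Pi_1=p\Pi_1^\vee$, so $(\Pi_1,p^{-1}Q)$ is self-dual. Its rank is even, so by (F3) its determinant lies in the same square class as that of $M_1$. It is therefore isometric to $H^m$.

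Consequently $\Pi_1[1/p]$ and $M_1[1/p]$ are both hyperbolic. This gives $\Pi_z[1/p]\cong V_p^\diamond$, contradicting (F3).

**Step 2: the remaining locus.** Let $B\subset Z_{\mathbb F}$ be a smooth connected affine locally closed subvariety with no supersingular points. We must show that $\dim B\le m-2$.

Choose a $p$-adically complete smooth lift $R$ of $\mathcal O(B)$, and let $P=\mathbf V(R)$. The special endomorphisms embed $\Lambda_p$ isometrically in the horizontal sections of $P$. Put
$$\widetilde\Lambda=\Lambda_p[1/p]\cap P.$$
It is contained in $\Lambda_p^\vee$, so it is a $\mathbb Z_p$-lattice of rank $r$. Its elements are horizontal, and $\widetilde\Lambda/p\to P/p$ is injective.

The finitely many nonzero elements of $\widetilde\Lambda/p$ are therefore nonzero sections of a vector bundle on the integral variety $B$. Choose $z\in B(\mathbb F)$ at which none of them vanishes. Specialization maps $\widetilde\Lambda$ into $\Pi_z$, and $\widetilde\Lambda/p\to\Pi_z/p$ is injective by the choice of $z$. By Lemma 3, the image of $\widetilde\Lambda\otimes\mathbb F$ in $\mathrm{Fil}^0_z/\mathrm{Fil}^1_z$ has dimension $r$.

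Each $\lambda\in\widetilde\Lambda/p$ lies in $\mathrm{Fil}^0$ at every closed point, hence on all of $B$. Let $w$ be a local generator of $\mathrm{Fil}^1$. Differentiating $[w,\lambda]=0$ gives
$$[\nabla_\xi w,\lambda]=0\qquad(\xi\in T_zB).$$
Since $B\to X_{\mathbb F}$ is unramified, (F2) shows that $\xi\mapsto\nabla_\xi w$ embeds $T_zB$ in $\mathrm{Fil}^0_z/\mathrm{Fil}^1_z$. This space is nondegenerate of dimension $N-2$, and the image is orthogonal to an $r$-dimensional subspace. Hence $\dim B\le N-2-r=m-2$.

**Step 3: conclusion.** Étale locally, $Z$ is cut out in $X$ by equations $f_1,\dots,f_r$ of the divisors $Z(u_j)$. At a closed point of the special fibre, the local ring of $X$ is regular of dimension $N-1$. Its quotient by $(f_1,\dots,f_r,p)$ has dimension at most $N-2-r$. So $f_1,\dots,f_r,p$ is a regular sequence.

On the generic fibre, $f_1,\dots,f_r$ is a regular sequence by (F1). This proves Theorem B. ∎

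## 4. The self-dual formula

We restate the theorem of Li–Zhang in the global form that we need.

**Proposition 4.** *Let $u\in V^\diamond(\mathbb A_f^p)^{N-1}$ be admissible. Then $Z(u)$ is proper with empty generic fibre, $\alpha^\diamond(0,Q(u))=0$, and*
$$\chi\bigl(Z(u);\mathcal O_X\cdot Z(u_1)\cdots Z(u_{N-1})\bigr)\log p=i(K^\diamond)\,\frac{(\alpha^\diamond)'(0,Q(u))}{\mathrm{vol}\,\mathrm{SO}(L_p^\diamond)}.$$

*Proof.* The generic fibre is empty because $V^\diamond$ has no positive definite subspace of dimension $N-1$. By Lemma 3, all points of $Z(u)$ are supersingular. So $Z(u)$ is proper.

Let $V'$ be the positive definite rational space that agrees with $V^\diamond$ at all primes except $p$, and put $G'=\mathrm{GSpin}(V')$. The matrix $Q(u)$ is represented by $V_\ell^\diamond$ for every $\ell\ne p$. By parity it is not represented by $V_p^\diamond$, so $\alpha^\diamond(0,Q(u))=0$. It is then represented by $V'_p$, and hence by $V'$.

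By [HP, §7.2], the completion of $X_{\breve{\mathbb Z}_p}$ along the supersingular locus is
$$G'(\mathbb Q)\backslash\,\mathrm{RZ}\times G^\diamond(\mathbb A_f^p)/K^{\diamond p},\qquad\mathrm{RZ}=\bigsqcup_{j\in\mathbb Z}\mathrm{RZ}^{(j)}.$$
The group $G'(\mathbb Q_p)$ permutes the $\mathrm{RZ}^{(j)}$ transitively, and the scalar $p$ shifts $j$ by $2$.

The main theorem of [LZ] says that, for $x\in(V'_p)^{N-1}$ with $Q(x)$ nonsingular, the local special divisors satisfy
$$\chi\bigl(\mathrm{RZ}^{(0)},\mathcal O_{\mathcal Z(x_1)}\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}\mathcal O_{\mathcal Z(x_{N-1})}\bigr)\log p=\frac{(\alpha^\diamond)'(0,Q(x))}{\alpha^\diamond(0,S_0)}.$$
Here $S_0$ is unimodular of size $N-1$. Its integral representations by $L_p^\diamond$ form a torsor under $\mathrm{SO}(L_p^\diamond)$, so the denominator equals $\mathrm{vol}\,\mathrm{SO}(L_p^\diamond)$. By transitivity, the same formula holds on every $\mathrm{RZ}^{(j)}$.

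Under the uniformization, $Z(u)$ is the quotient by $G'(\mathbb Q)$ of a disjoint union of local cycles $\mathcal Z(x)$. The union is indexed by the pairs $(x,gK^{\diamond p})$ with $x\in(V')^{N-1}$ and $g^{-1}x\in K^{\diamond p}u$.

The group $G'(\mathbb Q)$ acts transitively on the possible $x$, with stabilizer $\mathbb Q^\times$. For fixed $x$, the possible cosets form a copy of $\mathbb A_f^{p,\times}/(K^{\diamond p}\cap\mathbb A_f^{p,\times})$. The number of pieces $\mathcal Z(x)\cap\mathrm{RZ}^{(j)}$ in the quotient is therefore
$$2\,\bigl|\mathbb Z_{(p)}^\times\backslash\mathbb A_f^{p,\times}/(K^{\diamond p}\cap\mathbb A_f^{p,\times})\bigr|.$$
This equals $i(K^\diamond)$, since $-1\notin K^\diamond$. ∎

## 5. The difference cycle

Return to $\Lambda=L^\perp$ with its basis $e$, and put $S=Q(e)$. Below, $\Lambda'$ runs over the lattices with $\Lambda\subset\Lambda'\subset p^{-1}\Lambda$. Following [HSY], put
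$$c(\Lambda')=(-1)^jp^{j(j-1)/2}\qquad\text{if }[\Lambda':\Lambda]=p^j.$$

Let $f:\Lambda_p\to M$ be an isometric embedding into a self-dual $\mathbb Z_p$-lattice. Then
$$\sum_{\Lambda':\,f(\Lambda')\subset M}c(\Lambda')=\begin{cases}1&\text{if $f$ is primitive,}\\0&\text{otherwise.}\end{cases}\tag{4}$$
Indeed, if the kernel of $f$ modulo $p$ has dimension $a$, the $q$-binomial theorem evaluates the sum as $\prod_{j=0}^{a-1}(1-p^j)$.

By Witt's theorem over $\mathbb F_p$ and Hensel's lemma, $\mathrm O(M)$ acts transitively on the primitive embeddings. So the number $\kappa$ of $\mathrm{SO}(L_p^\diamond)$-orbits of primitive embeddings $\Lambda_p\to L_p^\diamond$ is $1$ or $2$.

Assume now that $K=G(\mathbb A_f)\cap K^\diamond$. Fix $\mu\in(L^\vee)^n$, a corresponding $\nu\in(\Lambda^\vee)^n$, and $v\in\Omega_T^p$. Choose a basis $e'$ of each $\Lambda'$, and put
$$u=(e,v+\nu),\qquad u_{\Lambda'}=(e',v+\nu),\qquad D_i=Z(v_i+\nu_i).$$
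The tuples $u$ and $u_{\Lambda'}$ are admissible of length $r+n=N-1$.

**Proposition 5.** *We have*
$$\sum_{\Lambda'}c(\Lambda')\,\chi\bigl(Z(u_{\Lambda'});\mathcal O_X\cdot Z(e'_1)\cdots Z(e'_r)\cdot D_1\cdots D_n\bigr)=\kappa\,\chi_K(\mu,v).$$

*Proof.* For a coherent sheaf $\mathcal F$ on $Z(e)$, write $I(\mathcal F)=\chi(Z(u);\mathcal F\cdot D_1\cdots D_n)$.

**Step 1: reduction to the primitive components.** Restriction from $\Lambda'$ to $\Lambda$ defines a finite monomorphism $Z(e')\to Z(e)$, which is therefore a closed immersion. We have $Z(u_{\Lambda'})=Z(e')\times_{Z(e)}Z(u)$.

Theorem B applies to every $\Lambda'$, because $\Lambda$ is primitive in $L^\diamond$. So the equations of the $Z(e'_j)$ form a regular sequence along $Z(e')$. The left side of the proposition is thus the value of $I$ on the difference cycle
$$\mathcal D(\Lambda)=\sum_{\Lambda'}c(\Lambda')\,[\mathcal O_{Z(e')}]\in G_0(Z(e)).$$

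By Theorem B again, $\delta\le n$ on $Z(e)$, and the points with $\delta=n$ are exactly the generic points of the generic fibre.

On the generic fibre, the $p$-adic étale realization defines a locally constant $\mathrm{SO}(L_p^\diamond)$-orbit $o$ of embeddings $\Lambda_p\to L_p^\diamond$. In the notation of (F1), it is the orbit of $g_p^{-1}x$. Let $Y_o\subset Z(e)$ be the reduced closure of the part with orbit $o$.

The generic fibres are reduced, and that of $Z(e')$ is the union of the parts whose embeddings extend to $\Lambda'$. By (4), the length of $\mathcal D(\Lambda)$ at a generic point of $Y_o$ is $1$ if $o$ is primitive and $0$ otherwise. Lemma 1 gives
$$I(\mathcal D(\Lambda))=\sum_{o\text{ primitive}}I(\mathcal O_{Y_o}).$$

**Step 2: the orbit $o_1$ of the inclusion.** The tuple $\iota(e)$ defines a finite morphism $\pi:\mathcal M_K\to Z(e)$.

By Witt's theorem, every complex point of $Y_{o_1}$ is represented by a triple $(z,e,g)$. The conditions on this triple say that $z$ lies in the symmetric domain of $V$ and that $g\in G(\mathbb A_f)K^\diamond$. Since $K=G(\mathbb A_f)\cap K^\diamond$, the map $\pi$ is a bijection from $\mathrm{Sh}_K(\mathbb C)$ onto $Y_{o_1}(\mathbb C)$. Both generic fibres are smooth, so $\pi$ identifies them.

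The same equality of groups shows that $(e,v')\in K^{\diamond p}(e,v)$ if and only if $v'\in K^pv$. Hence
$$\mathcal Z_K(\mu,v)=\mathcal M_K\times_{Z(e)}Z(u).$$
Lemma 1 and (1) now give
$$I(\mathcal O_{Y_{o_1}})=I(\pi_*\mathcal O_{\mathcal M_K})=\chi_K(\mu,v).$$

**Step 3: the second orbit.** Suppose $\kappa=2$, and let $o_2$ be the other primitive orbit. We show that $I(\mathcal O_{Y_{o_2}})=I(\mathcal O_{Y_{o_1}})$.

Shrinking $K^{\diamond p}$ replaces $X$, $Z(e)$, $D_i$ and $Z(u)$ by finite étale covers. The cover of $Z(u)$ has constant degree, equal to the index between the two stabilizers of $u$. The $Y_o$ and the Koszul homology sheaves are replaced by their pullbacks. Euler characteristics are multiplicative in finite étale covers [Fu, §18.3], so both numbers are multiplied by this degree. We may therefore shrink $K^{\diamond p}$ freely.

Let $\rho\in\mathrm O(V^\diamond)(\mathbb A_f^p)$ be the reflection that fixes the $N-1$ components of $u$. The orthogonal group acts on $G^\diamond$ through the Clifford algebra. Replacing $K^{\diamond p}$ by $K^{\diamond p}\cap{}^\rho K^{\diamond p}$, we may assume that it is $\rho$-stable.

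Choose a reflection $h\in\mathrm O(L^\diamond)$. Then $\rho h^{-1}$ has determinant $1$, so it lifts to some $g_0\in G^\diamond(\mathbb A_f^p)$.

The canonical model, its Kuga–Satake abelian scheme and its special endomorphisms are functorial for isometries of $L^\diamond$. Composing the isomorphism induced by $h$ with the prime-to-$p$ Hecke translation by $g_0^{-1}$ gives an automorphism $\theta$ of $X$. It acts on special endomorphisms, and on complex points it is given by
$$(z,x,g)\longmapsto(hz,\ hx,\ {}^hg\cdot g_0^{-1}).$$

Thus $\theta$ changes prime-to-$p$ realizations by $\rho$. On the generic fibre it changes $p$-adic realizations by $h$. Since $\rho$ fixes $u$, the automorphism $\theta$ lifts compatibly to $Z(e)$, to every $D_i$, and to $Z(u)$. Since $\det h=-1$, it exchanges $Y_{o_1}$ and $Y_{o_2}$. The two numbers are therefore equal. ∎

## 6. The analytic difference

Keep the notation of §5. Put $T_{\Lambda'}=Q(u_{\Lambda'})$, and let $\phi_\mu$ be the characteristic function of $\mu+L_p^n$. The image of $K_L$ in $\mathrm{SO}(V_p)$ is $\bar K_L=\mathrm{SO}(V_p)\cap\mathrm{SO}(L_p^\diamond)$.

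**Proposition 6.** *If $p\in\mathrm{Diff}(T)$, then*
$$\sum_{\Lambda'}c(\Lambda')\,\frac{(\alpha^\diamond)'(0,T_{\Lambda'})}{\mathrm{vol}\,\mathrm{SO}(L_p^\diamond)}=\kappa\,\frac{\alpha'(0,T,\phi_\mu)}{\mathrm{vol}(\bar K_L)}.$$

*Proof.* For an integer $k\ge0$, put
$$M=L_p^\diamond\perp H^k,\qquad U=V_p\perp H^k[1/p],\qquad\Delta=[\Lambda^\vee:\Lambda],\qquad T^\diamond=Q(u).$$

**A Fubini formula.** Consider the projection $\Omega_{T^\diamond}(M[1/p])\to\Omega_S(M[1/p])$ onto the first $r$ vectors. Its fibre over $e$ is
$$\{(e,x+\nu):x\in\Omega_T(U)\}.$$
The measure on this fibre is the quotient measure for the map
$$(x,\lambda)\longmapsto\bigl(\tfrac12[e,\lambda],\ Q(x)+Q(\lambda)\bigr),\qquad x\in U^n,\quad\lambda\in\Lambda_p[1/p]^n.$$
The first component carries $(\Lambda_p^\vee)^n$, of volume $\Delta^{n/2}$, bijectively onto $\mathrm M_{r\times n}(\mathbb Z_p)$, of volume $1$. So the fibre measure is $\Delta^{n/2}\sigma_T$.

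Let $\Gamma$ be $\mathrm O(M)$ or $\mathrm{SO}(M)$. Let $C\subset\Omega_{T^\diamond}(M[1/p])$ be a compact open $\Gamma$-stable set lying over $\Gamma e$. Fubini's theorem gives
$$\sigma_{T^\diamond}(C)=\Delta^{n/2}\ \sigma_S(\Gamma e)\ \sigma_T\{x:(e,x+\nu)\in C\}.\tag{5}$$
This formula holds for every nonsingular $T$ and every $\nu$, with the corresponding $T^\diamond$.

**The primitive density.** Put $\beta(k)=\sigma_S(\mathrm O(M)e)$. This is the measure of the set of all primitive embeddings of $\Lambda_p$ in $M$. By (4) and (2),
$$\beta(k)=\sum_{\Lambda'}c(\Lambda')\,[\Lambda':\Lambda]^{\,r+1-N-2k}\,\alpha^\diamond(k,Q(e')).$$
So $\beta$ extends to a Laurent polynomial $\beta(s)$ in $p^{-s}$.

Apply (5) with $\Gamma=\mathrm O(M)$ to the set $C$ of tuples in $M^{N-1}$ that have moment matrix $T^\diamond$ and whose first $r$ vectors are primitive. For $x\in U^n$, we have $x+\nu\in M^n$ if and only if $x\in\mu+(L_p\perp H^k)^n$. So the last factor in (5) is $\alpha(k,T,\phi_\mu)$.

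We can also compute $\sigma_{T^\diamond}(C)$ by (4) and (2). Comparing the two expressions gives
$$\sum_{\Lambda'}c(\Lambda')\,[\Lambda':\Lambda]^{-2s}\,\alpha^\diamond(s,T_{\Lambda'})=\Delta^{n/2}\,\beta(s)\,\alpha(s,T,\phi_\mu)$$
for all integers $s=k\ge0$, and hence for all $s$.

Every $\alpha^\diamond(0,T_{\Lambda'})$ vanishes by Proposition 4, and $\alpha(0,T,\phi_\mu)$ vanishes because $p\in\mathrm{Diff}(T)$. Differentiating at $s=0$ gives
$$\sum_{\Lambda'}c(\Lambda')\,(\alpha^\diamond)'(0,T_{\Lambda'})=\Delta^{n/2}\,\beta(0)\,\alpha'(0,T,\phi_\mu).\tag{6}$$

**The volume.** Choose $x_0\in V_p^n$ with $Q(x_0)$ nonsingular. Apply (5) with $k=0$, $\nu=0$, $\Gamma=\mathrm{SO}(L_p^\diamond)$ and $C=\Gamma\cdot(e,x_0)$, and with $Q(x_0)$ in place of $T$.

The fibre of $C$ over $e$ is $\bar K_Lx_0$. The $\kappa$ primitive orbits have equal measure, since $\mathrm O(L_p^\diamond)$ permutes them transitively. Hence
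$$\mathrm{vol}\,\mathrm{SO}(L_p^\diamond)=\Delta^{n/2}\,\frac{\beta(0)}{\kappa}\,\mathrm{vol}(\bar K_L).\tag{7}$$
Dividing (6) by (7) proves the proposition. ∎

## 7. Proof of Theorem A

By linearity, assume $\varphi=\phi_\mu\otimes\varphi^p$. By Lemma 2, the product $\mathrm{vol}(K)\,\mathrm{Int}_K(T,\varphi)$ does not depend on the level $K$ fixing $\varphi$. Since $K_L$ fixes $\phi_\mu$, we may take $K=G(\mathbb A_f)\cap K^\diamond$ with $K^{\diamond p}$ sufficiently small. Then $K_p=K_L$ and $i(K)=i(K^\diamond)$.

If $\Omega_T^p$ is empty, both sides of the theorem vanish, by the definition of $\mathrm{Int}_K$ and by (3).

Otherwise, let $v\in\Omega_T^p$. Apply Proposition 4 to each term in Proposition 5, and then use Proposition 6. The factor $\kappa$ cancels, leaving
$$\chi_K(\mu,v)\log p=i(K)\,\frac{\alpha'(0,T,\phi_\mu)}{\mathrm{vol}(\bar K_L)}.$$

Each $K^p$-orbit in $\Omega_T^p$ has measure $\mathrm{vol}(\bar K^p)$. Summing over the orbits with weights $\varphi^p(v)$ gives
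$$\mathrm{Int}_K(T,\varphi)=\frac{i(K)}{\mathrm{vol}(\bar K)}\ \alpha'(0,T,\phi_\mu)\int_{\Omega_T^p}\varphi^p\,d\sigma_T.$$
By (3) and the definition of $\mathrm{vol}(K)$, this is the identity of Theorem A. ∎
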